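\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\calD}{\mathcal{D}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bdy}{\partial}
\newcommand{\lift}[1]{\widetilde{#1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{claim}[equation]{Claim}

\begin{document}

\title{Waves and the hyperbolicity of the disk complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, elementary proof of the theorem of Masur and
Schleimer that the disk complex of a handlebody is Gromov hyperbolic.
The constant of hyperbolicity we obtain is the same in every genus.
\end{abstract}
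\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{Sec:Introduction}

In this paper we use surgery to study the disk complex $\calD(V)$ of a
handlebody $V$.  Taking boundaries places $\calD(V)$ inside the curve
complex of $S = \bdy V$, which is hyperbolic~\cite{MasurMinsky99}.
Masur and Schleimer found that this inclusion distorts distance, so
hyperbolicity is not inherited.  Their main
theorem~\cite[Theorem~20.3]{MasurSchleimer13} says that $\calD(V)$ is
hyperbolic nonetheless.  We prove this directly, with a constant that
does not depend on $V$:

\begin{theorem}
\label{Thm:Main}
Suppose that $V$ is a handlebody of genus at least two.  Then the
one-skeleton of $\calD(V)$ is connected and $162$--hyperbolic.
\end{theorem}

In lower genus $\calD(V)$ has at most one vertex.  Our proof assumes
only Dehn's lemma, the irreducibility of $V$, and basic facts about
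curves on surfaces.

\subsection*{Earlier work}

Masur and Schleimer begin by classifying the subsurfaces responsible
for the distortion, which they call holes.  They then use train track
splitting sequences to estimate distance in terms of projections to
holes, and deduce hyperbolicity from the estimate.
Hamenst\"adt~\cite{Hamenstadt16}, building on~\cite{Hamenstadt19},
gave a second proof.  She starts with a graph of disks that embeds
quasi-isometrically in the curve complex, and recovers $\calD(V)$ by
repeatedly applying a combination theorem for relatively hyperbolic
graphs.  Both proofs use the hyperbolicity of the curve complex, an
analysis of $I$--bundles in $V$, and an induction over subsurfaces.
None of these appears below.  We know of no earlier bound independent
of the genus.  On the other hand, we do not reprove the other results
of~\cite{MasurSchleimer13}, such as the classification of holes, the
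distance estimate, and the algorithm for Hempel distance.

Our model is the unicorn argument of Hensel, Przytycki and
Webb~\cite{HenselEtAl15}, in the form given for curves by Przytycki
and Sisto~\cite{PrzytyckiSisto17}.  A {\em bicorn} between curves $a$
and $b$ is a curve made of one arc of each.  Bicorns form slim
triangles in the curve complex, and hyperbolicity then follows from a
criterion of Masur and Schleimer.  Vokes~\cite{Vokes19} observed that
the disk surgery sequences of Masur and Minsky~\cite{MasurMinsky04}
consist of bicorns, and deduced that the disk set is uniformly
quasi-convex in the curve complex.  We use essentially the same paths.
What is new is that they form slim triangles in the metric of
$\calD(V)$ itself; this is Proposition~\ref{Prop:Slim}.

\subsection*{Plan of the proof}

We work in the boundary of the universal cover of $V$.  This surface
is planar, so any two closed curves in it cross an even number of
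times.  Suppose that $a$, $b$ and $c$ bound disks, as does a bicorn
$x$ between $a$ and $b$.  We surger $c$ along the two sides of $x$ for
as long as possible.  The result is a bicorn $e$ between $c$ and one
of $a$, $b$.  If $e$ is close to $x$ we are done.

If not, we use the fact that the points of $x \cap e$ now come in
pairs, nested about a corner of $x$.  From the nesting we find an arc
of $x$ and an arc of $c$, each ending on the other.  We call their
union a {\em trap}.  By parity, any wave of $b$ entering the trap
forms a disk-bounding bicorn with one of its two arcs.  We rule out
the arc of $x$, and so obtain a bicorn between $b$ and $c$ that is
close to $x$.

\section{Background on meridians}
\label{Sec:Meridians}

Fix a handlebody $V$ of genus at least two and let $S = \bdy V$.

\subsection{Curves and disks}

All curves and arcs are compact, embedded and piecewise smooth, and
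curves are closed.  They are subsets of the surface, not isotopy
classes.  When we call two of them {\em transverse} we also mean that
neither passes through a corner or an endpoint of the other.

A curve in $S$ is {\em null} if it is null-homotopic in $V$.  A {\em
meridian} is a null curve that does not bound a disk in $S$.  By
Dehn's lemma and the irreducibility of $V$, the vertices of $\calD(V)$
are the isotopy classes of meridians.  Two vertices span an edge when
they have disjoint representatives.  For meridians $x$ and $y$ we
write $d(x,y)$ for the distance between their classes in the
one-skeleton.

\subsection{The planar cover}

Let $\lift{S}$ be the boundary of the universal cover of $V$.  The
word {\em lift} always refers to the covering $\lift{S} \to S$.  Its
deck group $\pi_1(V)$ is free, and so has no torsion.  A curve is null
exactly when its lifts are closed.

The universal cover of $V$ is a thickened tree, so every compact
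subset of $\lift{S}$ lies in the boundary of a three-ball.  The Jordan
curve theorem now gives two facts.  First, every curve in $\lift{S}$
separates.  Second, transverse curves in $\lift{S}$ meet in an even
number of points.  We refer to the latter as {\em parity}.

\subsection{Waves}

\begin{definition}
Suppose that $y$ is a null curve and $\sigma$ is an arc or a null
curve.  We say $\sigma$ {\em returns} to $y$ if some lift of $\sigma$
meets some lift of $y$ at least twice.  A {\em wave} for $y$ is an arc
that returns to $y$ and meets $y$ only in its endpoints.
\end{definition}

By parity, a null curve that meets $y$ transversely must return to
$y$.  The next lemma replaces the usual outermost arc argument.

\begin{lemma}
\label{Lem:Wave}
Suppose that $\sigma$ is transverse to the null curve $y$ and returns
to it.  Let $w \subset \sigma$ be a minimal subarc returning to $y$.
Then $w$ is a wave for $y$.  Furthermore, suppose that $z$ is a null
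curve, transverse to $\sigma$ and disjoint from $y$.  If no proper
subarc of $w$ returns to $z$ then $w$ misses $z$.
\end{lemma}

\begin{proof}
By minimality there are lifts $\lift{w}$ and $\lift{y}$ meeting
exactly in $\bdy \lift{w}$.  Close up $\lift{w}$ with an arc of
$\lift{y}$.  Any other lift of $y$, and any lift of $z$, meets the
resulting curve only in the interior of $\lift{w}$.  It does so at
most once by hypothesis, and hence not at all by parity.
\end{proof}

Suppose that $w$ is a wave for $y$.  Since lifts of $y$ separate, $w$
meets $y$ from the same side at both ends.  So a small regular
neighborhood of $y \cup w$ is a pair of pants, with one boundary
component parallel to $y$.  The other two components are the {\em
surgeries} of $y$ along $w$.  They have the following properties.
\begin{itemize}
\item Both are null and both miss $y \cup w$.
\item If $y$ is a meridian then at least one of them is a meridian.
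\item If $w \subset \sigma$, as in Lemma~\ref{Lem:Wave}, then each
  meets $\sigma$ in fewer points than $y$ does.
\end{itemize}

\section{Background on coarse geometry}
\label{Sec:Coarse}

A connected graph, with edges of length one, is $\delta$--{\em
hyperbolic} if each side of every geodesic triangle lies within
distance $\delta$ of the union of the other two.  The following
criterion is due to Masur and Schleimer~\cite{MasurSchleimer13}, who
derived it from work of Gilman.  We include a proof, following
Bowditch~\cite[Proposition~3.1]{Bowditch14}, for the constants that we
need.

\begin{proposition}
\label{Prop:Criterion}
Let $\calX$ be a graph.  Suppose that for all vertices $a, b$ we have
a set of vertices $P(a,b) = P(b,a)$ that contains $a$ and $b$ and
spans a connected subgraph.  Suppose also that:
\begin{itemize}
\item (Local) When $d(a,b) \leq 1$, every vertex of $P(a,b)$ is within
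  distance two of $a$.
\item (Slim) For any $a, b, c$, every vertex of $P(a,b)$ is within
  distance five of $P(a,c) \cup P(b,c)$.
\end{itemize}
Then $\calX$ is connected and $162$--hyperbolic.
\end{proposition}

\begin{proof}
Connectedness is immediate.  By bisection and induction on $k$, if
$[a,b]$ is a geodesic of length at most $2^k$ then $P(a,b)$ lies in
its $(5k+2)$--neighborhood.

Fix any geodesic $[a,b]$.  Let $R$ be the maximum of $d(x,[s,t])$,
taken over all subsegments $[s,t] \subset [a,b]$ joining vertices and
all $x \in P(s,t)$.  This is finite by the previous paragraph.  Choose
$s, t, x$ realizing it, and choose $q \in [s,t]$ with $d(x,q) = R$.
Let $s' \in [s,q]$ be the vertex at distance $2R + 11$ from $q$; if
there is none take $s' = s$.  Define $t' \in [q,t]$ in the same way.
Applying (Slim) at most twice, we find that $x$ is within distance ten
of one of the following:
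\[
P(s',t'), \qquad P(s,s') \mbox{ with } s \neq s', \qquad
P(t',t) \mbox{ with } t \neq t'.
\]
The second case gives $2R + 11 = d(q,[s,s']) \leq R + 10 + R$, which
is absurd.  The third is similar.  So $R \leq 5k + 12$, where $k =
\lceil \log_2 (4R + 22) \rceil$.  Thus $2^{k-1} < 20k + 70$.  This
forces $k \leq 8$ and $R \leq 52$.  In particular $P(a,b)$ lies in the
$52$--neighborhood of $[a,b]$.

Now let $q$ be any vertex of $[a,b]$.  Since $P(a,b)$ is connected, it
contains equal or adjacent vertices lying within distance $52$ of
vertices $s \in [a,q]$ and $t \in [q,b]$, respectively.  Then $d(s,t)
\leq 105$.  So $q$ is within distance $52$ of $s$ or $t$, and within
distance $104$ of $P(a,b)$.  It follows that, in any geodesic triangle
having $[a,b]$ as a side, $q$ is within distance $104 + 5 + 52 = 161$
of the other two sides.  Adding one accounts for points inside edges.
\end{proof}

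\section{Paths of digons}
\label{Sec:Paths}

Fix a hyperbolic metric on $S$.  From now on $a$, $b$ and $c$ denote
geodesic meridians; every vertex of $\calD(V)$ has exactly one such
representative.  It is convenient to use bicorns that have been pushed
off of the curves defining them.

\begin{definition}
A {\em digon} is a null curve $x = \alpha \cup \beta$, where the {\em
sides} $\alpha$ and $\beta$ are geodesic arcs meeting exactly in their
common endpoints, the {\em corners}.  The digon is {\em between} $a$
and $b$ if one side misses $a$ and the other misses $b$.  Let $P(a,b)$
be the set of isotopy classes of $a$, of $b$, and of all digons
between them.
\end{definition}

Distinct geodesics in the hyperbolic plane meet at most once, so two
geodesic arcs never bound a disk in $S$.  Thus every digon is a
meridian and $P(a,b)$ is a set of vertices of $\calD(V)$.

Digons arise from waves, as follows.  Suppose that $w$ is a geodesic
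wave for a null curve $y$, with both endpoints in the interior of a
geodesic arc of $y$.  Let $\sigma$ be the part of that arc bounded by
$\bdy w$.  Then $\sigma \cup w$ is a digon.  As $w$ meets $y$ from one
side, the two angles smaller than $\pi$ lie on the same side of this
digon.  Move each corner slightly into its angle and join the new
corners by geodesic arcs $\sigma'$ and $w'$.  Since half-planes are
convex, these run beside $\sigma$ and $w$ without touching them.  We
call $\sigma' \cup w'$ the {\em push-off} of $\sigma \cup w$.  It is a
digon, and it is one of the surgeries of $y$ along $w$.  If a given
geodesic meridian contains $\sigma$ or misses $\sigma$ then, for a
small enough push, it misses $\sigma'$.  The same holds for $w$ and
$w'$.

The paths in the next proof are the nested surgery sequences
of~\cite{MasurMinsky04}; see also~\cite{Vokes19}.

\begin{lemma}
\label{Lem:Paths}
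The set $P(a,b)$ spans a connected subgraph of $\calD(V)$.  If $d(a,b)
\leq 1$ then every vertex of $P(a,b)$ is within distance two of $a$.
\end{lemma}

\begin{proof}
Suppose that $x = \alpha \cup \beta$ is a digon, with $\alpha$ missing
$a$ and $\beta$ missing $b$.  If $x$ misses $b$ then $d(x,b) \leq 1$.
Otherwise Lemma~\ref{Lem:Wave} gives a wave $w \subset b$ for $x$.
Its endpoints bound a subarc $\sigma \subset \alpha$.  The push-off
$x'$ of $\sigma \cup w$ is between $a$ and $b$, misses $x$, and meets
$b$ in fewer points than $x$ does.  By induction, a path in $P(a,b)$
joins $x$ to $b$.  When $a \neq b$ the same argument applies to $x =
a$, taking $\alpha \subset a$ to be any arc with $a \cap b$ in its
interior.

If $d(a,b) \leq 1$ then $a$ and $b$ are equal or disjoint.  So either
$x$ misses $b$, or both sides of $x'$ miss $a$.  In either case
$d(x,a) \leq 2$.
\end{proof}

\section{Two consequences of parity}
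\label{Sec:Parity}

The lemmas of this section make no use of the hyperbolic metric.

\subsection{Surgering a path}

Our first lemma comes from surgering all vertices of a path along a
single arc.  The device is familiar from proofs of contractibility;
compare~\cite{Hatcher91, McCullough91}.

\begin{lemma}
\label{Lem:Retract}
Suppose that a meridian $x$ is divided into arcs $\alpha$ and $\beta$.
Suppose that $y_0, \ldots, y_n$ are meridians, transverse to $\alpha$
and $\beta$, with $y_k \cap y_{k+1} = \emptyset$ for all $k < n$.  If
$\alpha$ does not return to $y_0$, and if $y_n$ misses $\beta$, then
$d(x,y_0) \leq n + 1$.
\end{lemma}

\begin{proof}
Keeping $y_0$ and $n$ fixed, choose a sequence that satisfies the
hypotheses and minimizes $\sum |y_k \cap \alpha|$.  Suppose that
$\alpha$ returns to $y_n$.  Let $w$ be minimal among the subarcs of
$\alpha$ returning to some member of the sequence; say $w$ returns to
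$y_k$.  Then $k > 0$.  By Lemma~\ref{Lem:Wave} the arc $w$ is a wave
for $y_k$ and misses the neighbors of $y_k$ in the sequence.  It also
misses $\beta$.  Replace $y_k$ by a meridian obtained by surgery along
$w$.  This preserves the hypotheses and lowers the sum, a
contradiction.

So $\alpha$ does not return to $y_n$.  As $y_n$ misses $\beta$, a lift
of $y_n$ meets a lift of $x$ at most once.  By parity $y_n$ misses
$x$.
\end{proof}

\subsection{Traps}

\begin{definition}
\label{Def:Trap}
A {\em trap} is a union $T = u \cup \xi$ of two arcs in $S$ with the
following properties.
\begin{itemize}
\item The arcs meet only in the four points of $\bdy u \cup \bdy \xi$.
  Each arc has both endpoints in the interior of the other, and meets
  it from the same side at both.
\item There are lifts $\lift{u}$ and $\lift{\xi}$, and a deck
  transformation $h \neq 1$, so that $\bdy \lift{u} \subset
  \lift{\xi}$ and $\bdy \lift{\xi} \subset h\lift{u}$.
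\item The curve $u \cup \xi'$ is a meridian, where $\xi' \subset \xi$
  is the subarc bounded by $\bdy u$.
\end{itemize}
\end{definition}

Let $u' \subset u$ be the subarc bounded by $\bdy \xi$.  The second
property implies that the curve $u' \cup \xi$ is null.

\begin{lemma}
\label{Lem:Trap}
Suppose that $T = u \cup \xi$ is a trap.
\begin{enumerate}
\item Some meridian misses $T$.
\item If a null curve $z$ is transverse to $u$ and $\xi$, and meets
  $T$, then $u$ or $\xi$ returns to $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $T$ consists of the meridian $y = u \cup \xi'$
together with the two arcs $\eta_1, \eta_2$ of $\xi \smallsetminus
\xi'$.  By the first property of traps these arcs leave $y$, at $\bdy
u$, on a common side.  They also arrive at $y$, at $\bdy \xi$, on a
common side.  If these sides agree then a parallel copy of $y$, on the
other side, misses $T$.

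Suppose that the sides differ.  Then a regular neighborhood $N$ of $T$
is an annulus about $y$ together with two bands, each joining one
boundary component of the annulus to the other.  As $S$ is orientable,
$N$ is a two-holed torus.  Each component of $\bdy N$ follows, in
order, $\eta_1$, an arc of $y$ joining the points of $\bdy \xi$, then
$\eta_2$, and an arc of $y$ joining the points of $\bdy u$.  Since $y$
is null, we may replace these arcs of $y$ by $u'$ and $\xi'$ without
changing the homotopy class in $V$.  The result is $u' \cup \xi$, so
both components of $\bdy N$ are null.  If both bounded disks in $S$
then $S$ would be a torus.  Thus one of them is a meridian.

For (2), suppose that neither arc returns to $z$, and fix a lift
$\lift{z}$.  If $\lift{z}$ meets $h^k\lift{u}$ then it does so exactly
once.  That arc is closed up by a subarc of $h^k\lift{\xi}$, so by
parity $\lift{z}$ meets $h^k\lift{\xi}$.  In the same way, if
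$\lift{z}$ meets $h^k\lift{\xi}$ then it meets $h^{k+1}\lift{u}$.
Since $z$ meets $T$ we may choose $\lift{z}$ to meet $\lift{u} \cup
\lift{\xi}$.  Then $\lift{z}$ meets $h^k\lift{u}$ for every $k \geq
1$.  This is impossible, as $\lift{z}$ is compact and $h$ has infinite
order.
\end{proof}

\section{Hyperbolicity}
\label{Sec:Hyperbolicity}

Theorem~\ref{Thm:Main} is now reduced to:

\begin{proposition}
\label{Prop:Slim}
Suppose that $a$, $b$ and $c$ are geodesic meridians.  Then every
vertex of $P(a,b)$ is within distance five of $P(a,c) \cup P(b,c)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Lemma~\ref{Lem:Paths} and Proposition~\ref{Prop:Slim} give the
hypotheses of Proposition~\ref{Prop:Criterion}.
\end{proof}

It remains to prove Proposition~\ref{Prop:Slim}.  There is nothing to
do if $c = b$, or if the given vertex is $a$ or $b$.  So assume that
$c \neq b$ and fix a digon $x = \alpha \cup \beta$, with $\alpha$
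missing $a$ and $\beta$ missing $b$.  These conditions are open, so we
may assume that $x$ is transverse to $c$ and misses $b \cap c$.

\subsection{Improving the third meridian}

Consider all pairs $(e,\gamma)$ where
\begin{itemize}
\item $e$ is a meridian whose class lies in $P(a,c) \cup P(b,c)$,
\item $\gamma \subset e$ is a geodesic arc that either lies in $c$ or
  misses $c$,
\item $x \cap e$ lies in the interior of $\gamma$, and
\item $x$, $b$ and $\gamma$ are pairwise transverse, with no point
  common to all three.
\end{itemize}
There is such a pair with $e = c$.  Fix a pair minimizing $|x \cap
e|$.

\begin{claim}
\label{Clm:NoReturn}
Neither $\alpha$ nor $\beta$ returns to $e$.
\end{claim}

\begin{proof}
Suppose that $\alpha$ does.  By Lemma~\ref{Lem:Wave} there is a wave
$w \subset \alpha$ for $e$.  Its endpoints bound a subarc $\sigma
\subset \gamma$.  Let $e' = \sigma' \cup w'$ be a generic push-off of
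$\sigma \cup w$.  Then $\sigma'$ misses $c$, while $w'$ misses both
$a$ and $x$.  So $e'$ is between $a$ and $c$, and $(e',\sigma')$ is a
pair as above.  But $|x \cap e'| < |x \cap e|$, a contradiction.  The
argument for $\beta$ is the same, with $b$ in place of $a$.
\end{proof}

If $d(x,e) \leq 4$ we are done.  So assume from now on that $d(x,e)
\geq 5$.  We will show that $x$ is within distance five of $P(b,c)$.
The curve $a$ plays no further role, and we no longer need the sides
of $x$ to be geodesic.  Besides general position, we retain only the
following facts.
\begin{itemize}
\item[(i)] The arc $\beta$ misses $b$.  No disk in $S$ is bounded by a
  subarc of $\alpha$ and a subarc of $b$.
\item[(ii)] The set $x \cap e$ lies in the interior of $\gamma$.
  Neither $\alpha$ nor $\beta$ returns to $e$.
\end{itemize}

\begin{claim}
\label{Clm:Tight}
After an isotopy of $x = \alpha \cup \beta$ preserving (i) and (ii),
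we also have:
\begin{itemize}
\item[(iii)] No disk in $S$ is bounded by a subarc of $x$ and a subarc
  of $\gamma$.
\end{itemize}
\end{claim}

\begin{proof}
Suppose that $D$ is an innermost such disk, bounded by $\xi \subset x$
and $u \subset \gamma$.  Any arc of $x$ in the interior of $D$ would
have both ends on $u$, and so would cut off a smaller such disk.  Thus
$x \cap D = \xi$.  Since $D$ lifts, (ii) implies that one endpoint of
$\xi$ lies in $\alpha$ and the other in $\beta$.  So $\xi \cap \alpha$
is a single arc.  By (i), no arc of $b \cap D$ has both ends on $\xi$.
Since $b$ and $u$ are geodesic, none has both ends on $u$.  So every
arc of $b \cap D$ runs from $\xi$ to $u$.

It follows that there is an isotopy of $S$, supported near $D$ and
preserving $b$ setwise, that carries $\xi$ across $D$ to just beyond
$u$.  Apply this to $\alpha$ and $\beta$, leaving $e$ where it is.  As
$b$ is preserved, so is (i).  The points of $x \cap e$ lying in $\xi$
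disappear, the others do not move, and no new ones are created.  So
(ii) and general position are preserved, while $|x \cap e|$ decreases.
Repeat until (iii) holds.
\end{proof}

\subsection{Building the trap}

By (ii) and parity, a lift of $x$ and a lift of $e$ that meet do so in
exactly two points: one over $\alpha$ and one over $\beta$.  We call
the images of these points {\em partners}.  This divides the non-empty
set $x \cap e$ into pairs.

Fix a corner $p$ of $x$.  Each pair of partners bounds an arc $\xi
\subset x$ containing $p$, and also an arc $u \subset \gamma$.  If
$\lift{x}$ and $\lift{e}$ are lifts meeting over this pair, then the
lifts $\lift{\xi} \subset \lift{x}$ and $\lift{u} \subset \lift{e}$
form a curve in $\lift{S}$.  We make two observations.
\begin{itemize}
\item The arc $u$ meets $x$ from the same side at both of its ends,
  and $\xi$ meets $e$ from the same side at both of its ends.  This is
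  because $\lift{x}$ and $\lift{e}$ separate and meet only twice.
\item If $\xi$ contains a point of $x \cap e$ then it contains the
  partner of that point.  The same holds for $u$.  This is parity: any
  other lift of $e$ meets $\lift{\xi} \cup \lift{u}$ only in
  $\lift{\xi}$, and any other lift of $x$ meets it only in $\lift{u}$.
\end{itemize}
By the second observation the arcs $\xi$ are nested.  Number the pairs
so that
\[
p \in \xi_1 \subset \xi_2 \subset \cdots \subset \xi_n,
\]
and let $u_i \subset \gamma$ be the arc with the same endpoints as
$\xi_i$.

Call an index $i$ {\em good} if $u_i$ contains no pair of smaller
index.  In this case $y_i = u_i \cup \xi_i$ is embedded and null.  By
(iii) it is a meridian.  Pushing $\xi_i$ off of $x$, to the side on
which $u_i$ leaves, gives an isotopic curve $y_i'$ that meets $x$ only
where the interior of $u_i$ does.  By (ii), the arc $\alpha$ does not
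return to $y_i'$.

\begin{claim}
\label{Clm:Trap}
There are good indices $i < j$ so that $T = u_i \cup \xi_j$ is a trap
containing both $y_i$ and $y_j$, and so that
\[
d(x,y_i) \geq 4 \quad \mbox{and} \quad d(x,y_j) \leq 3.
\]
\end{claim}

\begin{proof}
The index $1$ is good, and $\xi_1$ is a wave for $e$.  So $d(y_1,e)
\leq 1$ and hence $d(x,y_1) \geq 4$.  Let $i$ be the largest good
index with $d(x,y_i) \geq 4$.  Then $y_i'$ must meet $x$, so there is
a pair in the interior of $u_i$.  Let $j$ be the smallest index of
such a pair.  As $i$ is good we have $j > i$.  As $u_j$ lies in the
interior of $u_i$, the index $j$ is also good.  So $d(x,y_j) \leq 3$,
by the choice of $i$.

Since $\xi_i \subset \xi_j$ and $u_j \subset u_i$, both $y_i$ and
$y_j$ lie in $T$.  The intersection $u_i \cap \xi_j$ consists of the
pairs numbered $i$ and $j$.  Together with the first observation
above, this gives the first property of Definition~\ref{Def:Trap}.
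Since $y_i$ and $y_j$ are null, there are lifts and a deck
transformation $h$ with $\bdy \lift{u}_i \subset \lift{\xi}_j$ and
$\bdy \lift{\xi}_j \subset h\lift{u}_i$.  If $h$ were trivial then a
lift of $x$ would meet a lift of $e$ four times.  This gives the
second property.  The third holds because $y_i$ is a meridian.
\end{proof}

\subsection{Finishing the proof}

By Lemma~\ref{Lem:Trap}(1) there are meridians missing $T$.  Among
those transverse to $b$, choose $m$ to minimize $|m \cap b|$.  Since
$m$ misses $y_j$ we have
\[
d(x,m) \leq 4.
\]
If $m$ misses $b$ then $d(x,b) \leq 5$ and we are done.  Otherwise
Lemma~\ref{Lem:Wave} gives a wave $w \subset b$ for $m$.  This wave
must meet $T$; if it did not then surgery along $w$ would contradict
the choice of $m$.

Close up $w$ with an arc of $m$ to obtain a null curve $z$.  It meets
$T$ transversely, and only in the interior of $w$.  By
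Lemmas~\ref{Lem:Trap}(2) and~\ref{Lem:Wave}, one of $u_i$ and $\xi_j$
contains a wave $v$ for $z$.  The endpoints of $v$ bound an arc
$\sigma$ in the interior of $w$.  Thus
\[
f = \sigma \cup v
\]
is a null curve that misses $m$.

Suppose that $v \subset \xi_j$.  The endpoints of $v$ lie on $b$, and
so in the arc $\xi_j \smallsetminus \beta$.  Hence all of $v$ lies in
that arc.  By (i) the curve $f$ is a meridian missing $\beta$.
Perturb $m$ and $f$ to be transverse to $\alpha$ and $\beta$, and
apply Lemma~\ref{Lem:Retract} to the sequence $y_i', m, f$.  We find
that $d(x,y_i) \leq 3$, contrary to Claim~\ref{Clm:Trap}.

We deduce that $v \subset u_i \subset \gamma$.  So $v$ is a geodesic
arc that lies in $c$ or misses $c$, while $\sigma$ lies in $b$.  Thus
$f$ is a digon, and its push-off is between $b$ and $c$.  Finally,
\[
d(x,f) \leq d(x,m) + 1 \leq 5.
\]
This proves Proposition~\ref{Prop:Slim}, and with it
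Theorem~\ref{Thm:Main}. \qed

\begin{thebibliography}{99}

\bibitem{Bowditch14}
Brian~H. Bowditch.
\newblock Uniform hyperbolicity of the curve graphs.
\newblock {\em Pacific J. Math.}, 269(2):269--280, 2014.

\bibitem{Hamenstadt16}
Ursula Hamenst\"adt.
\newblock Hyperbolic relatively hyperbolic graphs and disk graphs.
\newblock {\em Groups Geom. Dyn.}, 10(1):365--405, 2016.
\newblock arXiv:1403.0910.

\bibitem{Hamenstadt19}
Ursula Hamenst\"adt.
\newblock Asymptotic dimension and the disk graph~I.
\newblock {\em J. Topol.}, 12, 2019.
\newblock arXiv:1101.1843.

\bibitem{Hatcher91}
Allen Hatcher.
\newblock On triangulations of surfaces.
\newblock {\em Topology Appl.}, 40(2):189--194, 1991.

\bibitem{HenselEtAl15}
Sebastian Hensel, Piotr Przytycki, and Richard C.~H. Webb.
\newblock 1-slim triangles and uniform hyperbolicity for arc graphs
and curve graphs.
\newblock {\em J. Eur. Math. Soc.}, 17(4):755--762, 2015.
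\newblock arXiv:1301.5577.

\bibitem{MasurMinsky99}
Howard~A. Masur and Yair~N. Minsky.
\newblock Geometry of the complex of curves. I. Hyperbolicity.
\newblock {\em Invent. Math.}, 138(1):103--149, 1999.

\bibitem{MasurMinsky04}
Howard~A. Masur and Yair~N. Minsky.
\newblock Quasiconvexity in the curve complex.
\newblock In {\em In the tradition of Ahlfors and Bers, III}, volume
355 of {\em Contemp. Math.}, pages 309--320. Amer. Math. Soc., 2004.

\bibitem{MasurSchleimer13}
Howard Masur and Saul Schleimer.
\newblock The geometry of the disk complex.
\newblock {\em J. Amer. Math. Soc.}, 26(1):1--62, 2013.
\newblock arXiv:1010.3174.

\bibitem{McCullough91}
Darryl McCullough.
\newblock Virtually geometrically finite mapping class groups of
$3$-manifolds.
\newblock {\em J. Differential Geom.}, 33(1):1--65, 1991.

\bibitem{PrzytyckiSisto17}
Piotr Przytycki and Alessandro Sisto.
\newblock A note on acylindrical hyperbolicity of mapping class
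groups.
\newblock arXiv:1502.02176.

\bibitem{Vokes19}
Kate~M. Vokes.
\newblock Uniform quasiconvexity of the disc graphs in the curve
graphs.
\newblock arXiv:1703.10595.

\end{thebibliography}

\end{document}
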